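\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\law}{\mathscr{L}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Old}{\mathcal{O}}
\newcommand{\tE}{\widetilde{\IE}}
\newcommand{\diam}{\mathrm{diam}}

\begin{document}

\title{\bf\large DISTANCES IN PREFERENTIAL ATTACHMENT GRAPHS AND STEIN'S METHOD}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For linear preferential attachment graphs with power law exponent larger than three, we find the asymptotic distribution, in total variation, of the distance between two randomly chosen vertices, and we locate the diameter up to an additive constant. Both differ from their known first order asymptotics by an explicit multiple of $\log\log n$. We also obtain the limit laws for first passage percolation on these graphs. The proofs combine Stein's method for the Poisson distribution with sharp estimates for a killed random walk.
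\end{abstract}

\section{Introduction}

The preferential attachment graphs of \cite{baal99,brst01} are the standard model for two features of real networks: the degrees follow a power law, and the vertices are close to each other. The first feature is understood at the level of distributional approximation. In particular, Ross~\cite{ros13} used Stein's method to show that the in-degree of a randomly chosen vertex is within $O(\log(n)/n)$, in total variation, of a mixture of negative binomial distributions.

Less is known about the second feature. Distances are of order $\log\log n$ when the power law exponent is below three \cite{dhh10,dmm12,cgh19}, and of order $\log n/\log\log n$ when it equals three \cite{bori04}. For exponents above three the order $\log n$ was found in \cite{dhh10}, and the constant remained open for fifteen years. For a slight variant of the model below, van der Hofstad and Zhu \cite{hozh25} proved that the typical distance is $(1+o(1))\log_\nu n$, with $\nu$ as in \eqref{const}, and Du, Gong, Li and Zhu \cite{dglz25} proved the same for the diameter. To our knowledge these are the best results available. Our main results, Theorems~\ref{thmmain} and~\ref{thmdiam}, replace their $o(\log n)$ errors by a limit law and by a bounded error, respectively.

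We work with the model of \cite{ros13}. Fix an integer $m\geq2$ and $\delta>0$. For $e=1,\dots,mn$ in turn, edge $e$ joins the point $e$ to a point $j\leq e$, chosen with probability proportional to $\delta/m$ plus the current degree of $j$; here $e$ itself counts as having degree one. Then, for $v=1,\dots,n$, the points $m(v-1)+1,\dots,mv$ are merged into a vertex $v$. Call the resulting graph $G_n$. Its power law exponent is $3+\delta/m$. Each vertex \emph{issues} $m$ edges, and we call the other endpoint of an edge its \emph{head}. Smaller vertices are called \emph{older}. The following constants are used throughout:
\begin{equation}\label{const}
\begin{gathered}
\chi=\frac{m+\delta}{2m+\delta},\quad a=\chi-\tfrac12,\quad
\omega_+=\sqrt{(m+\delta)(m+\delta+1)},\quad \omega_-=\sqrt{m(m-1)},\\
\rho=m(m+\delta)+\omega_+\omega_-,\qquad b=\frac{\rho}{\omega_+\omega_-},\qquad
\nu=\frac{\rho}{(2m+\delta)a}=\frac{2\rho}{\delta}.
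\end{gathered}
\end{equation}

The edges carry independent lengths distributed as a random variable $Y>0$. We assume that either $Y\equiv1$, which gives the graph distance, or $Y$ is non-arithmetic. Define $\alpha>0$ by $\nu\IE e^{-\alpha Y}=1$, and let $\mu$ and $\sigma^2$ be the mean and variance of the tilted distribution $\nu e^{-\alpha y}\IP(Y\in dy)$. Set
\[
\kappa_0=\frac{a}{\rho^2\sqrt{2\pi b}},\qquad \kappa=\kappa_0c_Y(\alpha\mu)^{3/2},\qquad
c_Y=\begin{cases}\nu/(\nu-1),& Y\equiv1,\\ 1/(\alpha\mu),&\text{otherwise.}\end{cases}
\]
If $Y\equiv1$, then $\alpha=\log\nu$ and $\mu=1$. Our limits are expressed through the P\'olya point tree of \cite{bbcs14}.

\begin{definition}\label{deftree}
Each individual $z$ has a mark $(U_z,\Gamma_z,j_z)$. The root has $U$ uniform on $(0,1)$, $\Gamma\sim\mathrm{Gamma}(m+\delta)$ and $j=m$. An individual with mark $(U,\Gamma,j)$ has two kinds of children.
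\begin{enumerate}
\item There are $j$ older children. Their $U$-marks have density $\chi y^{\chi-1}U^{-\chi}$ on $(0,U)$, their $\Gamma$-marks are $\mathrm{Gamma}(m+\delta+1)$, and their $j$-marks are $m$.
\item The $U$-marks of the younger children form a Poisson process on $(U,1)$ with intensity $(1-\chi)\Gamma U^{\chi-1}y^{-\chi}$. Their $\Gamma$-marks are $\mathrm{Gamma}(m+\delta)$, and their $j$-marks are $m-1$.
\end{enumerate}
All choices are independent, and the edges have independent lengths distributed as $Y$. Let $|z|$ be the generation of $z$ and $l_z$ the length of the path from the root to $z$. With $x_z=a\log(1/U_z)$, put
\[
H(z)=U_z^{-1/2}\bigl\{j_z\omega_+(x_z+b)+\Gamma_z\omega_-x_z\bigr\},\qquad
W_r=\sum_{|z|=r}e^{-\alpha l_z}H(z).
\]
\end{definition}

The number of younger children of the root has the mixed negative binomial distribution of \cite{ros13}. We show in Lemma~\ref{lemmart} that $W_r$ converges almost surely to a limit $W\in(0,\infty)$. Below, $W'$ is a copy of $W$, $\mathcal E$ is standard exponential, $\mathcal N$ is standard normal, and these four variables are independent. Let $D_n$ be the length of a shortest path between two independent uniform vertices $o_1,o_2$ of $G_n$.

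\begin{theorem}\label{thmmain}
If $Y\equiv1$, then as $n\to\infty$,
\[
\dtv\Bigl(\law(D_n),\ \law\Bigl(\Bigl\lceil\log_\nu n+\tfrac32\log_\nu\log n+\log_\nu\frac{\mathcal E}{\kappa WW'}\Bigr\rceil\Bigr)\Bigr)\to0 .
\]
\end{theorem}

\begin{theorem}\label{thmdiam}
There is a constant $C_{m,\delta}$ such that, with probability tending to one, $G_n$ is connected and its diameter for the graph distance satisfies
\[
\Bigl|\diam(G_n)-\log_\nu n-\tfrac12\log_\nu\log n-2\log_m\log n\Bigr|\leq C_{m,\delta}.
\]
\end{theorem}

The proof of Theorem~\ref{thmmain} also covers first passage percolation, which was treated for exponents below three in \cite{joko20}.

\begin{theorem}\label{thmfpp}
If $Y$ is non-arithmetic and $\ell_n$ is the number of edges of a shortest path from $o_1$ to $o_2$, then
\[
\Bigl(\alpha D_n-\log n-\tfrac32\log\log n,\ \frac{\ell_n-\log(n)/(\alpha\mu)}{\sigma\sqrt{\log(n)/(\alpha\mu^3)}}\Bigr)
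\ \xrightarrow{d}\ \Bigl(\log\frac{\mathcal E}{\kappa WW'},\ \mathcal N\Bigr).
\]
\end{theorem}

\begin{remark}
In the configuration model, under moment conditions on the degrees, distances are a multiple of $\log n$ plus a tight term \cite{hhv05,bhh17}. Theorems~\ref{thmmain} and~\ref{thmfpp} show that this universal behavior fails for preferential attachment, however light the power law. The reason is that along a path, $\log(n/v)$ performs a centered random walk which must stay non-negative, since no vertex $v$ is younger than $n$. Such a walk returns to its starting region at time $t$ with probability of order $t^{-3/2}$. We do not obtain rates of convergence, and the method does not cover $\delta\leq0$.
\end{remark}

\begin{remark}
Several ingredients come from earlier work. The urn representation and the local limit are due to \cite{bbcs14}; see \cite{ghhr22} for the present variant. Killed branching random walks on a logarithmic age scale were used for preferential attachment in \cite{demo13}. The constant $\nu$ was computed in \cite{hhr23}, and path counting is the method of \cite{dhh10,hozh25}. Stein's method was applied to distances in \cite{bare01}. Our lower bound for the diameter uses vertices with minimal neighborhoods, as in \cite{cgh19}, and the count of far pairs is in the spirit of \cite{bofe82}.
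\end{remark}

Section~\ref{secrw} studies the killed walk and the variable $W$. In Section~\ref{secpath} we turn these results into estimates for paths in $G_n$. Theorems~\ref{thmmain} and~\ref{thmfpp} are proved in Section~\ref{sectyp}, and Theorem~\ref{thmdiam} in Section~\ref{secdiam}. The letters $c$ and $C$ denote positive constants, not depending on $n$, whose values may vary between occurrences.

\section{A killed random walk}\label{secrw}

Let $q=1-1/b=m(m+\delta)/\rho$. Since $m(m+\delta)>(m-1)(m+\delta+1)$, we have $1/2<q<1$. Consider a walk with states $(x,s)\in[0,\infty)\times\{+,-\}$. It moves a standard exponential distance in direction $s$, is killed if it lands below zero, and otherwise keeps its direction with probability $q$. Writing $e_s(x,y)=e^{-|y-x|}\I[s(y-x)>0]$, its transition operator is
\[
Pf(x,s)=\int_0^\infty e_s(x,y)\{qf(y,s)+(1-q)f(y,-s)\}\,dy.
\]
Define $k_1^{ss'}(x,y)=\I[s=s']e_s(x,y)$, and let $k_{t+1}=Pk_t$, where $P$ acts on $(x,s)$. Thus $k_t^{ss'}(x,y)\leq1$ is the density of arriving at $y$ at step $t$, by a move in direction $s'$. Put $g(x,+)=x+b$ and $g(x,-)=x$.

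\begin{lemma}\label{lemrw}
The following hold.
\begin{enumerate}
\item $Pg=g$.
\item There is $C_0$ such that for all small $\theta\geq0$ there is a function $\phi_\theta$ with $\frac12e^{\theta x/a}\leq\phi_\theta(x,s)\leq e^{\theta x/a}$ and $P\phi_\theta\leq e^{C_0\theta^2}\phi_\theta$.
\item For $x\neq y$ and $t\geq1$ we have $k_t^{ss'}(x,y)\leq C(1+x)(1+y)t^{-3/2}$. Uniformly for bounded $x\neq y$,
\[
t^{3/2}k_t^{ss'}(x,y)\to(2\pi b^3)^{-1/2}g(x,s)g(y,-s')\quad\text{as }t\to\infty.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Item 1 is a direct integration. For the other items, first let $0<z<1$ and put
\[
\xi=\sqrt{(1-z)(1-(2q-1)z)},\qquad R=\frac{z(1-q)}{1-zq+\xi}=\frac{1-zq-\xi}{z(1-q)} .
\]
Changing the sign of $\xi$ replaces $R$ by $1/R$, and $1/R-R=2\xi/(z(1-q))$. The function $\phi(x,+)=e^{\xi x}$, $\phi(x,-)=Re^{\xi x}$ satisfies $zP\phi\leq\phi$, with equality if the killing is removed. Choosing $z$ so that $\xi=\theta/a$, we have $1-z=O(\theta^2)$ and $R\uparrow1$ as $\theta\downarrow0$. This gives Item 2, with $\phi_0=1$.

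For Item 3, we may assume by continuity that $x,y>0$. Fix $y$ and $s'$. The function $K_s(x)=\sum_{t\geq1}z^tk_t^{ss'}(x,y)$ is the unique bounded solution of $K=zk_1+zPK$. Equivalently, it is bounded, $K_-(0)=0$, for $x\neq y$ it solves
\[
K_s-sK_s'=z\{qK_s+(1-q)K_{-s}\},\qquad s=\pm,
\]
and $K_s(y-)-K_s(y+)=sz\I[s=s']$. Two solutions of the differential equation are
\[
(p_+,p_-)=(R,1)e^{-\xi x},\qquad (\bar p_+,\bar p_-)=(1/R,1)e^{\xi x}.
\]
Let $f_s=(\bar p_s-p_s)/(2\xi)$, that is,
\begin{equation}\label{fs}
f_-(x)=\frac{\sinh\xi x}{\xi},\qquad f_+(x)=\frac{\sinh\xi x}{\xi R}+\frac{e^{-\xi x}}{z(1-q)}.
\end{equation}
Then $f_-(0)=0$ and $f_+p_--p_+f_-=1/(z(1-q))$, so
\[
K_s(x)=z^2(1-q)\times\begin{cases}f_s(x)p_{-s'}(y),&x<y,\\ p_s(x)f_{-s'}(y),&x>y.\end{cases}
\]

Let $z_0>1$ be the midpoint of the two zeros of $\xi^2$, and fix $z_1\in(1,z_0)$. The quadratic $\xi^2$ takes values in $(-\infty,0]$ only between its zeros and on the line $\operatorname{Re}z=z_0$. Hence $\xi$ and $K_s(x)$ extend analytically to the disc $|z|\leq z_1$ slit along $[1,z_1]$, with $\operatorname{Re}\xi\geq0$. On the circle $|z|=z_1$, the quantities $1/\xi$, $R$ and $1/R$ are bounded, so $K_s(x)$ is bounded uniformly in $x$ and $y$. On the upper side of the slit $\xi=-i|\xi|$ and $|R|=1$. Crossing the slit exchanges $p$ and $\bar p$ and preserves $f$. Cauchy's formula therefore gives
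\[
k_t^{ss'}(x,y)=\frac{1-q}{\pi}\int_1^{z_1}z^{1-t}\,|\xi|\,f_s(x)f_{-s'}(y)\,dz+O(z_1^{-t}),
\]
uniformly in $x,y$. By \eqref{fs}, $|f_s(x)|\leq g(x,s)$ on the slit, and $f_s(x)\to g(x,s)$ locally uniformly as $z\downarrow1$. Also $|\xi|\sim\sqrt{2(1-q)(z-1)}$. Both claims now follow from $\int_1^{z_1}z^{1-t}\sqrt{z-1}\,dz\sim\frac12\sqrt\pi\,t^{-3/2}$.
\end{proof}

Let $S_t$ be a sum of $t$ independent edge lengths, and write $\tE$ for expectation when the lengths have the tilted distribution. Then
\begin{equation}\label{tilt}
\nu^t\IE[e^{-\alpha S_t}F(S_t)]=\tE F(S_t),\qquad\text{and so}\qquad \nu^t\IP(S_t\leq y)\leq e^{\alpha y}.
\end{equation}
Choose $\alpha'$ with $\nu\IE e^{-\alpha'Y}\leq e^{-1}$, and let $C_1=2+2\alpha'/\alpha$. We now fix $\theta>0$ so small that Item 2 of Lemma~\ref{lemrw} applies and
\begin{equation}\label{theta}
\theta\leq a/2,\qquad C_0C_1\theta\leq1/20,\qquad e^{C_0\theta^2}\,\tE e^{-\theta\alpha Y/2}<1 .
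\end{equation}
The last condition can be met because its left side is $1-\theta\alpha\mu/2+O(\theta^2)$. For an individual $z$ and $l\geq0$, put
\[
A_z=(1+\Gamma_z)(1+x_z)U_z^{-1/2},\qquad \Psi(z,l)=A_ze^{-\alpha l}(1+l)^{3/2}.
\]

\begin{lemma}\label{lemmart}
The sequence $W_r$ is a martingale, and its limit $W$ is almost surely positive. Moreover, $\IE\sum_{|z|=r}\Psi(z,l_z)\leq C(1+r)^{3/2}$.
\end{lemma}

\begin{proof}
For a function $f(x,s)\geq0$, let $f^\sharp(z)=U_z^{-1/2}\{j_z\omega_+f(x_z,+)+\Gamma_z\omega_-f(x_z,-)\}$. In Definition~\ref{deftree}, substitute $x=a\log(1/y)$ and use $1-\chi=m/(2m+\delta)$. This gives
\begin{equation}\label{many}
\IE\Bigl[\sum_{z'\text{ child of }z}f^\sharp(z')\Bigm|\text{mark of }z\Bigr]=\nu\,(Pf)^\sharp(z),
\end{equation}
where the older children give the term with $s=+$ and the younger children the term with $s=-$. As $H=g^\sharp$, it follows that $W_r$ is a martingale. Given $(U_z,j_z)$ and the kind of $z$, the mark $\Gamma_z$ has a fixed gamma distribution. Hence $\IE\sum_{|z|=r}A_z\leq C\,\IE\sum_{|z|=r}H(z)\leq C\nu^r$, and the last assertion follows from \eqref{tilt}.

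For positivity we use an $L^p$ bound with $p=1+\theta$, as in \cite{big92}. Start the tree from a root $o$ with an arbitrary fixed mark. We first claim that
\begin{equation}\label{onestep}
\IE\Bigl(\sum_{|z|=1}H(z)\Bigr)^p\leq CA_o^p .
\end{equation}
For the at most $m$ older children this holds because $p<2\chi$. The sum over the younger children is a Poisson sum, so its $p$th moment is at most $(\IE\sum H)^p+\IE\sum H^p$. The first term is at most $CA_o^p$ by \eqref{many}. So is the second, because $(1+x_z)U_z^{-1/2}$ is smaller at a younger child than at $o$.

Next,
\[
(1+x_z)^pU_z^{-p/2}\leq C(1+x_o)^pU_o^{-\theta/2}U_z^{-1/2}\bigl(1+(U_o/U_z)^\theta\bigr).
\]
Applying \eqref{many} to $\phi_0$ and $\phi_\theta$ thus gives $\IE\sum_{|z|=r}A_z^p\leq C\nu^re^{C_0\theta^2r}A_o^p$. For independent centered variables, the $p$th absolute moment of the sum is at most twice the sum of the $p$th absolute moments \cite{vbe65}. With \eqref{onestep}, this yields
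\[
\IE|W_{r+1}-W_r|^p\leq C\,\IE\sum_{|z|=r}e^{-p\alpha l_z}A_z^p\leq C\bigl(e^{C_0\theta^2}\tE e^{-\theta\alpha Y}\bigr)^rA_o^p .
\]
By \eqref{theta} this decays geometrically, so $\IE W=H(o)$ and $\IE W^p\leq CA_o^p$.

Now average over $\Gamma_o$, with either of the two gamma distributions. H\"older's inequality gives $\IP(W>0)\geq c$, uniformly in $U_o$ and $j_o$. Let $\mathcal F_r$ be generated by the tree up to generation $r$, omitting the $\Gamma$-marks of generation $r$. That generation is non-empty since $m\geq2$, so $\IP(W>0\mid\mathcal F_r)\geq c$ for all $r$. L\'evy's zero-one law gives $W>0$ almost surely.
\end{proof}

The last lemma of this section handles the edge lengths. Let
\[
\Phi(y)=\sum_{t\geq1}\nu^tt^{-3/2}\IP(S_t\leq y).
\]

\begin{lemma}\label{lemren}
As $y\to\infty$, through the integers if $Y\equiv1$, we have
\[
\Phi(y)\sim c_Y\mu^{3/2}y^{-3/2}e^{\alpha y}.
\]
If $Y$ is non-arithmetic and $h$ is fixed, then the terms with $t\leq y/\mu+(h+o(1))\sigma\sqrt{y/\mu^3}$ form a fraction $\IP(\mathcal N\leq h)+o(1)$ of $\Phi(y)$.
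\end{lemma}

\begin{proof}
By \eqref{tilt}, $e^{-\alpha y}\Phi(y)=\sum_tt^{-3/2}\tE J_t$, where $J_t=e^{-\alpha(y-S_t)}\I[S_t\leq y]$. The key renewal theorem gives $\sum_t\tE J_t\to c_Y$. The tilted distribution has exponential moments, so for each $\eps>0$ the terms with $|t-y/\mu|>\eps y$ have an exponentially small sum. We may therefore replace $t^{-3/2}$ by $(y/\mu)^{-3/2}$, which proves the first claim.

For the second, let $\tau$ be the first $t$ with $S_t>y-y^{1/4}$. The terms with $t<\tau$ or $t>\tau+y^{1/3}$ contribute $o(1)$ to $\tE\sum_tJ_t$. The overshoot at $\tau$ is tight, so by the key renewal theorem, the conditional mean of $\sum_{t\geq\tau}J_t$ given the walk up to $\tau$ is bounded and tends to $c_Y$ in probability. The central limit theorem for $\tau$ finishes the proof.
\end{proof}

\section{Counting paths}\label{secpath}

Fix $\beta>0$ with $\beta\leq\theta/2$ and $\chi+4\beta<1$. Split the vertices into the old set $\Old=\{v\leq n^\beta\}$ and its complement $V$. Partition $V$ into intervals, called \emph{windows}, of sizes between $n^{\beta/2}$ and $3n^{\beta/2}$. Write $e\to u$ if edge $e$ has head $u$.

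\begin{lemma}\label{lemurn}
There is a random environment, given which the heads of the edges are independent. It includes independent $\mathrm{Gamma}(m+\delta)$ variables $\Gamma_1,\Gamma_2,\dots$. For almost every environment, the following hold for all large $n$, with non-random constants.
\begin{enumerate}
\item If $e$ is issued by $v\in V$, and $u\in V$ is older than $v$, then
\[
\IP(e\to u)=(1+O(n^{-c}))\frac{\Gamma_u}{2m+\delta}u^{\chi-1}v^{-\chi}.
\]
Also $\IP(e\to v)\leq C\log^2(n)/v$ and $\IP(e\to\Old)=(1+o(1))(n^\beta/v)^\chi$.
\item If $e$ is issued by $v>n/2$ and $u\in\Old$, then $\IP(e\to u)\geq n^{-1+\beta}$.
\item $\Gamma_u\leq\log^2n$ for $u\leq n$. On each window, the averages of $\Gamma_u$, $\Gamma_u^2$ and $\Gamma_u^3$ are within $n^{-c}$ of their means. The empirical distribution of $(u/n,\Gamma_u)$, $u\leq n$, converges to the product of the uniform and gamma distributions.
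\end{enumerate}
\end{lemma}

\begin{proof}
Choose the point to which edge $e$ attaches by asking, for $j=e,e-1,\dots$, whether it is $j$, until the answer is yes. The answers to the questions about $j$ form a P\'olya urn with initial weights $1+\delta/m$ and $(j-1)(2+\delta/m)$, and these urns are independent. Let $\gamma_j$ and $\gamma_j'$ be independent gamma variables with these two parameters, and let $\psi_j=\gamma_j/(\gamma_j+\gamma_j')$, so that $\psi_1=1$. By de Finetti's theorem we may assume that, given these variables, the edges are independent and $e$ attaches to $j$ with probability $\psi_j\prod_{i=j+1}^e(1-\psi_i)$. Let $\Gamma_u$ be the sum of $\gamma_j$ over the $m$ points of $u$.

By the Borel--Cantelli lemma, almost surely for large $j$,
\[
j^{-3/2}\leq\gamma_j\leq\tfrac1{2m}\log^2j,\quad
\gamma_j'=(2+\tfrac\delta m)j+O(j^{2/3}),\quad
\sum_{i\leq j}\gamma_i=(1+\tfrac\delta m)j+O(j^{2/3}).
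\]
Taking logarithms and summing by parts gives
\[
\prod_{i=j+1}^e(1-\psi_i)=(j/e)^\chi(1+O(j^{-1/3})),
\]
and Item 1 follows. In Item 2, the probability is at least $\psi_{mu}\prod_{i=2}^{mn}(1-\psi_i)$, which is at least a positive random multiple of $n^{-3\beta-\chi}$. Item 3 follows from the strong law, and from Markov's inequality with high moments and the Borel--Cantelli lemma.
\end{proof}

\emph{From now on we fix such an environment, and all probabilities are conditional on it.} The theorems follow from their conditional versions by bounded convergence. For a vertex $u$ we define $x_u$, $A_u$ and $\Psi(u,l)$ as in Section~\ref{secrw}, with $U_u=u/n$.

A \emph{path} $\pi$ consists of distinct vertices $\pi_0,\dots,\pi_\ell$ and distinct edges, the $i$th of which is issued by the younger of $\pi_{i-1}$ and $\pi_i$. It is \emph{open} if each of these edges has the older of its two vertices as head. We write $L_i$ for the total length of the first $i$ edges. Let $T=\lfloor C_1\log n\rfloor$, and let $N_t(u,v)$ be the expected number of open paths in $V$ from $u$ to $v$ with $t$ edges.

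\begin{lemma}\label{lempath}
Let $u\neq v$ be in $V$ and $1\leq t\leq T$.
\begin{enumerate}
\item $N_t(u,v)\leq C\nu^tt^{-3/2}A_uA_v/n$.
\item $\sum_yN_t(u,y)(1+\Gamma_y)^2(n/y)^{1/2+\theta}\leq C\nu^te^{C_0\theta^2t}(1+\Gamma_u)(n/u)^{1/2+\theta}$.
\item Suppose that only $j_u$ specified edges issued by $u$, and $j_v$ issued by $v$, may be used, and that the interior vertices must avoid a set of size at most $\log^2n$. Then, uniformly for bounded $A_u$ and $A_v$, the expected number is
\[
\nu^tt^{-3/2}n^{-1}\bigl(\kappa_0H(u)H(v)+o(1)\bigr)\quad\text{as }t,n\to\infty.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Say that a step has direction $+$ if it goes to an older vertex, that is, if $x$ increases. By Lemma~\ref{lemurn}, an edge between $y$ and $y'$ is open with probability
\[
(1+O(n^{-c}))\,\Gamma_{y\wedge y'}(2m+\delta)^{-1}(yy')^{-1/2}e^{-|x_y-x_{y'}|}.
\]
The error factors multiply to $1+O(n^{-c})$ along a path, and we ignore them. Assign the factor $\Gamma$ to the older vertex and the choice of the edge to the younger one. An interior vertex $y$, entered in direction $s$ and left in direction $s'$, then carries the factor $Q_{ss'}(\Gamma_y)$, where
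\[
Q_{++}(\Gamma)=Q_{--}(\Gamma)=m\Gamma,\qquad Q_{+-}(\Gamma)=\Gamma^2,\qquad Q_{-+}(\Gamma)=m(m-1).
\]
An endpoint carries its $\Gamma$ if it is the older vertex of its step, and otherwise its number of available edges. For $y,y'\in V$ define
\[
\hat P\bigl((y,s),(y',s')\bigr)=e_s(x_y,x_{y'})\,\frac{a}{y'}\,\frac{Q_{ss'}(\Gamma_{y'})\,\omega_{s'}}{\rho\,\omega_s},
\]
and define $\hat k_t$ from $\hat P$ as $k_t$ was defined from $P$. Sum over all vertex sequences from $u$ to $v$ with first direction $s$ and last direction $s'$, allowing repeated vertices and omitting the two endpoint factors. The total weight is
\begin{equation}\label{weight}
(uv)^{-1/2}\,\nu^t\,\frac{a\,\omega_s}{\rho\,\omega_{s'}}\,\hat k_t^{ss'}(u,v).
\end{equation}

We compare $\hat P$ with $P$. Identify a window $\{i+1,\dots,i'\}$ with the interval $[x_{i'},x_i)$, whose length is $O(n^{-\beta/2})$. The mean of $Q_{ss'}(\Gamma)\omega_{s'}/(\rho\omega_s)$ is $q$ if $s=s'$ and $1-q$ otherwise. So by Item 3 of Lemma~\ref{lemurn}, the masses which $\hat P$ and $P$ send from any point of one window to a different window, with a given new direction, agree up to a factor $1+O(n^{-c})$. Each kernel sends mass $O(n^{-c})$ to any single window. In particular, the row sums of $\hat P$ are at most $1+O(n^{-c})$.

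It follows that sequences with two consecutive terms in the same window contribute $O(Tn^{-c})$, and that the other sequences can be compared window by window. Therefore
\[
\hat k_t^{ss'}(u,v)=k^{*,ss'}_t(x_u,x_v)+O(n^{-c}),
\]
where $k^*\leq k$ refers to the walk which is also killed above $x_{\lfloor n^\beta\rfloor}$. Item 1 follows from Lemma~\ref{lemrw} and \eqref{weight}, because $n^{-c}=o(T^{-3/2})$.

The same comparison shows that $\hat P\phi_\theta\leq e^{C_0\theta^2}(1+O(n^{-c}))\phi_\theta$. Iterate this $t-1$ times, and bound the last step by
\[
\sum_y(1+\Gamma_y)^3y^{-1}e^{-|x_y-x|}e^{\theta x_y/a}\leq Ce^{\theta x/a}.
\]
This gives Item 2.

For Item 3, the sequences which repeat a vertex or meet the forbidden set contribute $O(n^{-c})$ to $\hat k_t$. For bounded $x_u$, Markov's inequality with $\phi_\theta$ shows that the walk passes $x_{\lfloor n^\beta\rfloor}$ within $T$ steps with probability at most $CTn^{-(1-\beta)\theta+\theta/20}$. Thus $k^*_t=k_t+O(n^{-c})$. Now insert Item 3 of Lemma~\ref{lemrw} into \eqref{weight}, use $1/\omega_{s'}=b\,\omega_{-s'}/\rho$, restore the endpoint factors, and sum over $s$ and $s'$.
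\end{proof}

In the rest of this section, $w=w(n)$ satisfies $\alpha w/\log n\to1$, and
\[
\Lambda=e^{\alpha w}w^{-3/2}/n=n^{o(1)}.
\]
Since $\nu^t\IP(S_t\leq w)\leq e^{\alpha'w-t}$, for each fixed $r$ and large $n$ we have
\begin{equation}\label{long}
\sum_{t\geq T-2r}\nu^t\IP(S_t\leq w)\leq1/n .
\end{equation}
Lemma~\ref{lemren} gives $\Phi(y)\leq Ce^{\alpha y}(1+y)^{-3/2}$ for $y\geq0$, and $1+w\leq(1+w-l)(1+l)$ for $0\leq l\leq w$. So by Item 1 of Lemma~\ref{lempath}, for $l,l'\geq0$,
\begin{equation}\label{key}
\sum_{1\leq t\leq T}N_t(y,y')\,\IP(l+S_t+l'\leq w)\leq C\Lambda\,\Psi(y,l)\,\Psi(y',l').
\end{equation}
The next lemma removes several kinds of atypical paths.

\begin{lemma}\label{lemfirst}
Let $u\neq v$ be in $V$ with $A_u,A_v\leq M$. The constants $C$ below may depend on $M$.
\begin{enumerate}
\item Consider the open paths from $u$ which either lie in $V$, have $T$ edges and have length at most $w$; or have at most $T$ edges, have length at most $w/2$, and lie in $V$ apart from a last vertex in $\Old$. Their expected number is at most $n^{-c}$.
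\item Let $\Pi$ be the set of open paths in $V$ from $u$ to $v$ with at most $T$ edges and length at most $w$. There is $c_1>0$ such that for all $r\geq0$,
\[
\IE\sum_{\pi\in\Pi}\ \sum_{r\leq i<\ell}\Psi(\pi_i,L_i)^\theta\leq C\Lambda e^{-c_1r},
\]
where $\ell$ is the number of edges of $\pi$. The expected number of paths in $\Pi$ which contain a vertex with $A>n^{1/10}$ is at most $n^{-c}$.
\item Let $X\subseteq V$ have at most $2\log^2n$ vertices, all with $A\leq n^{1/10}$. Consider tuples of two or more edge-disjoint open paths in $V$, each with at most $T$ edges and both ends in $X$, and with total length at most $w$. Their expected number is at most $n^{-3/5+o(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Item 2 of Lemma~\ref{lempath} repeatedly. It also holds for $t=0$, with $N_0(u,y)=\I[y=u]$ and $C$ depending on $M$. Note that $e^{C_0\theta^2T}\leq n^{\theta/20}$.

In Item 1, the paths of the first kind contribute at most $Cn^{\theta/20-1}$, by \eqref{long}. An edge issued by $y$ has its head in $\Old$ with probability at most $2(n^\beta/y)^{1/2+\theta}$. So by \eqref{tilt}, the paths of the second kind contribute at most
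\[
CTn^{-(1-\beta)(1/2+\theta)+\theta/20}e^{\alpha w/2}\leq n^{-\theta/4}.
\]

For Item 2, split the path at $y=\pi_i$ and apply \eqref{key} to the second part. Since $A_y^{1+\theta}\leq C(1+\Gamma_y)^2(n/y)^{1/2+\theta}$, the terms with index $i$ contribute at most
\begin{align*}
C\Lambda\sum_yN_i(u,y)\,\IE\Psi(y,S_i)^{1+\theta}
&\leq C\Lambda\,\nu^ie^{C_0\theta^2i}\,\IE e^{-(1+\theta/2)\alpha S_i}\\
&=C\Lambda\bigl(e^{C_0\theta^2}\tE e^{-\theta\alpha Y/2}\bigr)^i.
\end{align*}
The first claim follows from \eqref{theta}. For the second, replace $\Psi^\theta$ by $(n^{-1/10}A_y)^\theta$ in this computation. The resulting bound is $C\Lambda T^{5/2}n^{-\theta/10+\theta/20}$.

For Item 3, we have $N_t(y,y')\leq C\nu^tn^{-4/5}$ for $y,y'\in X$. By \eqref{tilt}, the expected number is at most $e^{\alpha w}\sum_{j\geq2}(C|X|^2Tn^{-4/5})^j$.
\end{proof}

We will apply these estimates after exploring part of the graph. Call a conditioning \emph{tame} if it fixes the heads, and possibly the lengths, of some \emph{revealed} edges, and requires each other edge to avoid a set of heads having probability at most $n^{-c}$. The unrevealed edges remain independent. For a path of at most $T$ unrevealed edges which respects these requirements, the probability of being open changes by a factor $1+o(1)$. Thus the estimates above remain valid for such paths.

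Under a tame conditioning, suppose that we are given a set $F$ of at most $\log^2n$ vertices, disjoint sets $Z,Z'\subseteq F\cap V$ on which $A\leq n^{1/10}$, and numbers $l_z\geq0$ for $z\in Z\cup Z'$. Put
\[
\Xi=\sum_{z\in Z\cup Z'}\Psi(z,l_z).
\]

\begin{definition}\label{defbridge}
A \emph{bridge} is a path $\pi$ of $\ell\leq T$ unrevealed edges, from some $z\in Z$ to some $z'\in Z'$, with interior in $V\setminus F$. It is \emph{short} if it is open and $l_z+L_\ell+l_{z'}\leq w$. It is \emph{$\eta$-light} if $A\leq n^{1/10}$ at all its vertices,
\[
\sum_{0\leq i<\ell}\Psi(\pi_i,l_z+L_i)\leq\eta,
\]
and the same inequality holds for the reversed path, with $l_{z'}$ in place of $l_z$.
\end{definition}

For each bridge $\pi$, let $I_\pi$ be the indicator of an event which is determined by the edges of $\pi$, and on which $\pi$ is short and $\eta$-light. Discard the bridges with $\IE I_\pi=0$. Write $\pi\sim\pi'$ if $\pi\neq\pi'$ and they share a vertex. Bridges without a common vertex use different edges, so $\sim$ is a dependency graph for the indicators.

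\begin{lemma}\label{lemover}
For each bridge $\pi$, both $\IE I_\pi+\sum_{\pi'\sim\pi}\IE I_{\pi'}$ and $\IE[\sum_{\pi'\sim\pi}I_{\pi'}\mid I_\pi=1]$ are at most
\[
C\Lambda\,\eta(\Xi+\eta)+n^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $X$ consist of $Z$, $Z'$ and the vertices of $\pi$, and let $z,z'$ be the ends of $\pi$. Consider the first quantity. A bridge with an interior vertex on $\pi$ splits into two paths with ends in $X$, so these bridges are covered by Item 3 of Lemma~\ref{lemfirst}. Every other bridge meeting $\pi$ has $z$ or $z'$ as an end. Since $\Psi(z,l_z)\leq\eta$ and $\Psi(z',l_{z'})\leq\eta$, the bridges with such an end contribute at most $C\Lambda\eta\,\Xi$, by \eqref{key}.

For the second quantity, condition on the edges of $\pi$ and their lengths. An open bridge $\pi'\neq\pi$ consists of stretches along $\pi$ and at least one \emph{excursion}, that is, a subpath with ends in $X$ which uses no edge of $\pi$ and has no interior vertex in $X$. The excursions determine $\pi'$, and their edges are independent of the conditioning. The bridges with two or more excursions are covered by Item 3 of Lemma~\ref{lemfirst}.

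If there is only one excursion, then it starts either at some $y\in Z$, with offset $l_y$, or at some $\pi_i$ with $i<\ell$, reached along $\pi$ with offset $l_z+L_i$. The same holds at its other end. Since $\pi'\sim\pi$, at least one of the two ends lies on $\pi$. Summing \eqref{key} over the two ends, and using that $\pi$ is $\eta$-light, gives $C\Lambda\eta(\Xi+\eta)$.
\end{proof}

\section{Typical distance proof}\label{sectyp}

Theorems~\ref{thmmain} and~\ref{thmfpp} follow from one approximation result. Let
\[
w_n=\frac{\log n+\frac32\log\log n}{\alpha},
\]
and choose a threshold $w(\ell)$ for paths with $\ell$ edges as follows.
\begin{enumerate}
\item If $Y\equiv1$, let $w(\ell)$ be an integer $w$, not depending on $\ell$, such that $\alpha(w-w_n)\to y$ along a given subsequence. Put $\Theta=e^y$.
\item Otherwise fix $h,y_1,y_2\in\mathbb R$ and let $h_n=\log(n)/(\alpha\mu)+h\sigma\sqrt{\log(n)/(\alpha\mu^3)}$. Let $w(\ell)=w_n+y_1/\alpha$ for $\ell\leq h_n$, and $w(\ell)=w_n+y_2/\alpha$ for $\ell>h_n$. Put $\Theta=\IP(\mathcal N\leq h)e^{y_1}+\IP(\mathcal N>h)e^{y_2}$.
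\end{enumerate}
Call an open path from $o_1$ to $o_2$ with $\ell$ edges \emph{admissible} if its length is at most $w(\ell)$.

\begin{proposition}\label{propmain}
The probability that there is no admissible path tends to $\IE\exp(-\kappa\Theta WW')$.
\end{proposition}

We first record the local limit of \cite{bbcs14,ghhr22} in the marked form that we need. Fix $r\geq1$, and reveal all edges, with their lengths, which have an endpoint at graph distance less than $r$ from $o_1$ or $o_2$. Let $\mathcal R$ denote this information, including $o_1$ and $o_2$. Give each vertex $z$ that is found the mark $(z/n,\Gamma_z,j_z)$, where $j_z=m-1$ if $z$ was reached through an edge that it issues, and $j_z=m$ otherwise.

\begin{lemma}\label{lemloc}
With probability tending to one, the revealed graph consists of two disjoint trees. As marked trees, they converge jointly in distribution to generations $0,\dots,r$ of two independent copies of the tree of Definition~\ref{deftree}.
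\end{lemma}

\begin{proof}
Explore one vertex at a time. The marks of the roots converge by Item 3 of Lemma~\ref{lemurn}. Suppose that boundedly many vertices have been found, with marks in a compact set, and that we explore $z$, with $z/n\to U$ and $\Gamma_z\to\Gamma$. The previous steps alter the probabilities of unexplored heads by factors $1+o(1)$.

By Lemma~\ref{lemurn}, the heads $u$ of the $j_z$ unrevealed edges issued by $z$ are independent. The law of $(u/n,\Gamma_u)$ converges to the density $\chi y^{\chi-1}U^{-\chi}$ times the size biased $\mathrm{Gamma}(m+\delta)$ distribution, which is $\mathrm{Gamma}(m+\delta+1)$. This limit has total mass one.

Each unrevealed edge issued by a vertex $v>z$ has head $z$ independently, with probability $(1+o(1))\Gamma_zz^{\chi-1}v^{-\chi}/(2m+\delta)=O(1/n)$. So the marks of these vertices converge to the Poisson process of Definition~\ref{deftree}. In both cases, a vertex is found twice with probability $o(1)$. Induction on the number of steps completes the proof.
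\end{proof}

\begin{proof}[Proof of Proposition~\ref{propmain}]
Let $w=\max_\ell w(\ell)$, so that $\Lambda$ is bounded. We let $n\to\infty$, then $r\to\infty$, then $M\to\infty$. We work on the event that $A_{o_1},A_{o_2}\leq M$ and that the revealed graph consists of two disjoint trees in $V$, with at most $\log^2n$ vertices, all having $A\leq n^{1/10}$. Its probability tends to one in this limit.

On this event, conditioning on $\mathcal R$ is tame: the unrevealed edges are only required to avoid the vertices of generations less than $r$. Let $F$ be the vertex set of the two trees, let $Z$ and $Z'$ be their $r$th generations, and let $l_z$ be the length of the tree path from the root to $z$. Let $X$ be the number of admissible paths with at most $T$ edges which consist of a tree path, a bridge and a tree path. Let $X^*$ count those among them whose bridge is $\eta$-light, where $\eta=e^{-c_1r/(2\theta)}$. We prove four claims.

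\emph{1. With probability $1-o(1)$, every admissible path is counted by $X$.} If such a path meets $\Old$, then one of its ends is within length $w/2$ of $\Old$. So by Item 1 of Lemma~\ref{lemfirst}, we may assume that it lies in $V$ and has at most $T$ edges. Its unrevealed edges form subpaths with ends in $Z\cup Z'$ and interior outside $F$. By Item 3 of that lemma we may assume that there is only one, which is then a bridge.

\emph{2. The expectation of $X-X^*$, on our event, is at most $C_Me^{-c_1r/2}+o(1)$.} If a sum of non-negative terms exceeds $\eta$, then the sum of their $\theta$th powers exceeds $\eta^\theta$. Apply Item 2 of Lemma~\ref{lemfirst} to the whole path from $o_1$ to $o_2$ and to its reversal. This gives the bound $C_M\eta^{-\theta}e^{-c_1r}+o(1)$.

\emph{3. $\IE(X\mid\mathcal R)$ converges in distribution to $\kappa\Theta W_rW_r'$.} By Item 3 of Lemma~\ref{lempath}, the expected number of open bridges from $z$ to $z'$ with $t$ edges is $\nu^tt^{-3/2}n^{-1}(\kappa_0H(z)H(z')+o(1))$ as $t,n\to\infty$. By Item 1 of that lemma, bounded values of $t$ contribute $O(1/n)$. By Lemma~\ref{lemren} and \eqref{long}, uniformly for bounded $l=l_z+l_{z'}$,
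\[
\frac1n\sum_{t\leq T-2r}\nu^tt^{-3/2}\,\IP\bigl(l+S_t\leq w(t+2r)\bigr)\to c_Y(\alpha\mu)^{3/2}\,\Theta\,e^{-\alpha l}.
\]
Sum over $z\in Z$ and $z'\in Z'$, and apply Lemma~\ref{lemloc}.

\emph{4. With $\lambda=\IE(X^*\mid\mathcal R)$, the difference $\IP(X^*=0\mid\mathcal R)-e^{-\lambda}$ tends to zero in probability, as $n\to\infty$ and then $r\to\infty$.} For a sum of indicators $I_\pi$ with mean $\lambda$ and dependency graph $\sim$, Stein's method \cite[Theorem~1]{agg89} bounds the absolute value of this difference by
\[
\frac{1-e^{-\lambda}}{\lambda}\sum_\pi\Bigl((\IE I_\pi)^2+\sum_{\pi'\sim\pi}\bigl(\IE I_\pi\,\IE I_{\pi'}+\IE I_\pi I_{\pi'}\bigr)\Bigr).
\]
By Lemma~\ref{lemover}, this is at most $C\eta(\Xi+\eta)+2n^{-1/2}$. By Lemmas~\ref{lemloc} and~\ref{lemmart}, $\Xi$ converges in distribution to a variable with mean at most $C(1+r)^{3/2}$. Since $\eta$ is exponentially small in $r$, the claim follows.

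By Claim 2, $\IP(X\neq X^*)$ and $\IE(X\mid\mathcal R)-\lambda$ are both negligible in our limit. Hence the four claims show that the limit points of the probability in the proposition are within $o(1)$ of $\IE\exp(-\kappa\Theta W_rW_r')$, as $r\to\infty$. Finally, $W_r\to W$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmmain}]
Let $D_n'$ be the approximating variable in the theorem. For integers $w$,
\[
\IP(D_n'>w)=\IE\exp\bigl(-\kappa e^{\alpha(w-w_n)}WW'\bigr).
\]
Passing to subsequences, Proposition~\ref{propmain} shows that $\IP(D_n>w)-\IP(D_n'>w)\to0$ whenever $w-w_n$ is bounded. Since $0<W<\infty$, the sequence $D_n'-w_n$ is tight. Both variables are integer valued, so the total variation distance tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmfpp}]
Let $D_n^1$ and $D_n^2$ be the least lengths of paths from $o_1$ to $o_2$ with at most $h_n$ edges and with more than $h_n$ edges, respectively. Put $p_1=\IP(\mathcal N\leq h)$ and $p_2=1-p_1$. By Proposition~\ref{propmain}, the variables $\exp(\alpha(D_n^i-w_n))$, $i=1,2$, converge jointly to $\mathcal E_i/(\kappa p_iWW')$, where the $\mathcal E_i$ are standard exponentials, independent of each other and of $(W,W')$. The minimum of the two limits is distributed as $\mathcal E/(\kappa WW')$. Independently of its value, it is attained by the first with probability $p_1$, and there are no ties. As $h$ is arbitrary, the theorem follows.
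\end{proof}

\section{Diameter proof}\label{secdiam}

In this section $Y\equiv1$, so that $\Lambda=\nu^ww^{-3/2}/n$. The formula in Theorem~\ref{thmdiam} arises as follows. From the worst vertices, it takes $\log_m\log n$ steps to reach a set of order $\log n$ vertices. Two such sets are joined with overwhelming probability once $\Lambda$ is of order $1/\log n$, and
\begin{equation}\label{wdiam}
\Lambda\asymp1/\log n\quad\text{means that}\quad w=\log_\nu n+\tfrac12\log_\nu\log n+O(1).
\end{equation}
We use three standard inequalities.
\begin{enumerate}
\item \emph{Suen's inequality} \cite[Theorem~3]{jan98}. For indicators $I_\pi$ with dependency graph $\sim$, let $\lambda=\sum\IE I_\pi$, let $\Delta$ be the sum of $\IE I_\pi I_{\pi'}$ over unordered pairs $\pi\sim\pi'$, and let $\Delta_*=\max_\pi\sum_{\pi'\sim\pi}\IE I_{\pi'}$. Then
\[
\IP\Bigl(\sum I_\pi=0\Bigr)\leq\exp\Bigl(-\min\Bigl\{\frac{\lambda^2}{8\Delta},\frac{\lambda}{6\Delta_*},\frac\lambda2\Bigr\}\Bigr).
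\]
\item \emph{The local lemma} \cite[Lemma~5.1.1]{alsp08}, with weights $2\IP(E_i)$. Let the events $E_i$ be determined by sets of independent variables. Suppose that for each $i$, the events sharing a variable with $E_i$, including $E_i$, have total probability at most $1/8$. Then none of the events occurs with probability at least $\exp(-4\sum_i\IP(E_i))$.
\item \emph{Reimer's inequality} \cite{rei00}. On a finite product space, the probability that several events are certified by disjoint sets of coordinates is at most the product of their probabilities.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thmdiam}, upper bound]
Let $K=\lceil C_2\log n\rceil$ and $J=\lceil C_3\log n\rceil$, where $C_2$ and then $C_3$ are chosen large.

We first associate with each vertex $u$ a nearby set $\mathcal Y_u$ which attracts young edges. If $u\in\Old$, let $\mathcal Y_u=\{u\}$. Otherwise explore from $u$ breadth first, following only the edges issued by the vertices found. Stop when a head in $\Old$ appears, or $J$ edges have been revealed, or no edge is left to reveal. Call a head a \emph{repeat} if it has been seen before. Call it \emph{useful} if it lies in $\Old$, or if it is a vertex $y\leq n/2$ with $\Gamma_y\geq1$.

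Given the past, a head is a repeat with probability at most $n^{-\beta+o(1)}$, and it is useful with probability at least $c$. To see the latter for an edge issued by $v$, use $\Old$ if $v\leq4n^\beta$. Otherwise use the interval $(v/4,v/2]$ and the inequality $\Gamma\,\I[\Gamma\geq1]\geq\Gamma-1$. Hence, except with probability $O(n^{-2})$, there are at most $k_0=\lceil3/\beta\rceil$ repeats, and if $J$ edges are revealed, then at least $cJ/2$ heads are useful.

With probability tending to one, no vertex of $V$ has $m$ loops, because $\sum_{v\in V}(C\log^2(n)/v)^m\to0$. Then no exploration runs out of edges, since its oldest vertex would have $m$ loops. The sizes of the completed generations thus satisfy $g_{i+1}\geq\max\{1,mg_i-k_0\}$, and $g_{i+1}=mg_i$ for all but $k_0$ values of $i$. So the exploration has depth at most $\log_mJ+C$.

Let $\mathcal Y_u$ consist of the head in $\Old$ if there is one, and of the useful heads otherwise. By Lemma~\ref{lemurn}, with probability tending to one, every exploration is \emph{successful} in the following sense: $\mathcal Y_u\subseteq[1,n/2]$ lies within distance $\log_mJ+C$ of $u$, and
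\[
cJ/n\leq\IP(e\to\mathcal Y_u)\leq n^{-c}
\]
for each unrevealed edge $e$ issued by a vertex in $(n/2,n]$.

Now fix $u$ and $v$, and condition on successful explorations from both. The interval $(n/2,3n/4]$ contains at least $n/10$ unseen vertices with $\Gamma\leq2(m+\delta)$. For these vertices in turn, ask whether their first edge has its head in $\mathcal Y_u$, and reveal the head if so. Stop when a set $Z$ of $K$ such vertices has been found. If $C_3$ is large compared with $C_2$, this fails with probability at most $n^{-3}$. In the same way, find $Z'\subseteq(3n/4,n]$ joined to $\mathcal Y_v$. The resulting conditioning is tame. Let $F$ consist of $Z$, $Z'$ and the vertices of the two explorations, and put $l_z=0$. Each $z\in Z\cup Z'$ has $A_z\leq C$ and issues $m-1$ unrevealed edges, so $H(z)\geq\omega_+b$.

Let $w$ be the least positive integer with $\Lambda\geq1/K$. By Item 3 of Lemma~\ref{lempath}, the expected number of short bridges between given $z\in Z$ and $z'\in Z'$ is at least $c\Lambda$. By Item 2 of Lemma~\ref{lemfirst} with $r=0$, those which are not $\eta$-light contribute at most $C\Lambda\eta^{-\theta}+n^{-c}$. Fix a large constant $\eta$, and let $I_\pi$ indicate that $\pi$ is short and $\eta$-light. Then $\lambda\geq cK^2\Lambda\geq cK$.

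Since $\Xi\leq CK$ and $\Lambda\leq\nu/K$, Lemma~\ref{lemover} gives $\Delta_*\leq C$ and $\Delta\leq C\lambda$. These constants do not depend on $C_2$ or $C_3$. By Suen's inequality, there is no short bridge with probability at most $e^{-cK}$, which is at most $n^{-3}$ if $C_2$ is large. A union bound over $u$ and $v$ shows that, with probability tending to one, all distances are at most $w+2\log_mJ+C$. By \eqref{wdiam}, this is the upper bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmdiam}, lower bound]
We choose small constants $\zeta$ and $\eps'$, and then a small constant $\eps$. Let $r$ be the largest integer with $K:=m^r\leq\eps\log n$, and let $w$ be the largest integer with $\Lambda\leq\eps'/K$. By \eqref{wdiam}, it suffices to find two vertices at distance more than $w+2r$.

We first construct many trees which will be minimal neighborhoods. With $M=2(m+\delta+1)$, define the layers
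\[
V_i=\{u:\ 2^{i-r-2}n\leq n-u<2^{i-r-1}n,\ \Gamma_u\leq M\},\qquad 0\leq i\leq r.
\]
These lie in $(n/2,n]$. By Lemma~\ref{lemurn} and the inequality $\Gamma\,\I[\Gamma\leq M]\geq\Gamma-\Gamma^2/M$, we have $|V_0|\geq n^{1-o(1)}$, and an edge issued in $V_i$ has its head in $V_{i+1}$ with probability at least $c2^{i-r}$.

Take $\lceil n^{4\zeta}\rceil$ roots in $V_0$ and regard them as seen. From each root in turn, reveal the issued edges breadth first down to depth $r$. Abandon the attempt as soon as a head is not an unseen vertex of the next layer. Given the past, an attempt produces a complete $m$-ary tree with probability at least
\[
\prod_{i=0}^{r-1}(c2^{i-r})^{m^{i+1}}\geq e^{-CK}\geq n^{-\zeta},
\]
if $\eps$ is small. So with probability tending to one, there are at least $2J$ complete trees, where $J=\lfloor n^{2\zeta}\rfloor$. Moreover, except with probability $n^{8\zeta-1+o(1)}$, no revealed head is a previously seen vertex of a layer. Condition on such an outcome; the unrevealed edges keep their distributions. Let $F$ be the set of seen vertices, so that $|F|\leq n^{5\zeta}$, and group $2J$ complete trees into $J$ pairs.

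Consider one pair, with leaf sets $Z$ and $Z'$ of size $K$. Call it \emph{spoiled} if one of the following events occurs:
\begin{enumerate}
\item[(a)] for some unrevealed edge $e$, the head of $e$ is a non-leaf vertex of one of the two trees;
\item[(b)] some path of at most $w$ unrevealed edges from $Z$ to $Z'$, with interior in $V\setminus F$, is open.
\end{enumerate}
We apply the local lemma with one event for each edge in (a) and one for each path in (b). The events in (a) have probability at most $CK/n$ each. By \eqref{key}, those in (b) have total probability at most $CK^2\Lambda\leq CK$, and the paths with a given end contribute at most $CK\Lambda\leq C\eps'$. For $y\in V$ we have $A_y\leq n^{(1-\beta)/2+o(1)}$. So, splitting at $y$ and using Item 1 of Lemma~\ref{lempath}, the paths with a given interior vertex $y$ contribute at most $n^{-\beta+o(1)}$.

Each event involves at most $w$ edges, and at most two of them are issued in $Z\cup Z'$. The hypothesis of the local lemma therefore holds if $\eps'$ is small. Hence the pair is unspoiled with probability at least $e^{-CK}$, which is at least $n^{-\zeta}$ if $\eps$ is small.

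Next we exclude three events, in which all paths consist of unrevealed edges and ``leaf'' means a leaf of one of the $2J$ trees.
\begin{enumerate}
\item[(E1)] Some leaf is joined to $\Old$ by an open path with at most $w/2$ edges.
\item[(E2)] Some leaf is joined to another vertex of $F$ by an open path in $V$ with at most $w/2$ edges.
\item[(E3)] A path $\pi$ as in (b) is open for some pair, and a leaf of another pair is joined to $\pi$ by an open path in $V$ with at most $w/2$ edges, none of them in $\pi$.
\end{enumerate}
For a leaf $z$ and $y\in V$, Item 1 of Lemma~\ref{lempath} gives $\sum_{t\leq w/2}N_t(z,y)\leq n^{-\beta/2+o(1)}$. Together with Item 1 of Lemma~\ref{lemfirst}, this shows that the three events have total probability at most
\[
n^{o(1)}\bigl(Jn^{-c}+J|F|n^{-\beta/2}+J^2n^{-\beta/2}\bigr),
\]
which tends to zero if $\zeta$ is small.

If (E3) fails, then open paths as in (b) belonging to different pairs are disjoint. Indeed, if they met, we could follow one of them from its nearer end until it first hits the other. Since each edge has only one head, different pairs are then spoiled by disjoint sets of edges. By Reimer's inequality, the probability that (E3) fails and all pairs are spoiled is at most $(1-n^{-\zeta})^J\to0$.

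So with probability tending to one, (E1) and (E2) fail and some pair is unspoiled. The non-leaf vertices of its two trees meet only tree edges. Thus a path of at most $w+2r$ edges between the two roots would contain a subpath of at most $w$ edges from $Z$ to $Z'$, with interior outside both trees. As (b) does not occur, this subpath has an interior vertex in $F\cup\Old$. Following it from the end nearer to that vertex, until it first meets $F\cup\Old$ again, produces (E1) or (E2). This is a contradiction, so the two roots are at distance more than $w+2r$.
\end{proof}

\end{document}
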